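\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Rc}{\check R}
\newcommand{\ot}{\otimes}

\title{Ground States and Correlation Functions in $\fo_N$ Invariant\\
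and Higher Spin Integrable Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the antiferromagnetic Takhtajan--Babujian chains of arbitrary spin and the
$\fo_N$-invariant Reshetikhin chains, $N\geq3$. We prove that each of them has exactly one
ground state in infinite volume, that this state is gapless, and that its density matrices
are determined by the quantum Knizhnik--Zamolodchikov equations. For $\fo_N$ we solve these
equations by an explicit recurrence relation, which gives the correlation functions on any
number of sites. The proofs use neither the Bethe ansatz nor the string hypothesis. They rest
on an inequality between energy and entanglement entropy and, for higher spin, on a descent
through a sequence of Yangian modules.
\end{abstract}

\section{Introduction}

This paper deals with two families of integrable antiferromagnets with orthogonal symmetry.
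In the first family \cite{Res85} each site carries the vector representation of $\fo_N$.
In the second one \cite{Bab,Tak} each site carries an arbitrary irreducible representation
of $\fo_3$.

The algebraic Bethe ansatz for orthogonal models is now well developed. Liashyk, Pakuliak and
Ragoucy obtained recurrence relations for the Bethe vectors \cite{LPR24,LPR26}, and deduced from
them a sum formula for the scalar products and the Gaudin formula for the norms \cite{LPR25}.
The final goal of this program is the calculation of correlation functions in the thermodynamic
limit. Two obstacles remain. No determinant formula is known for the scalar products at general
rank. Moreover, for odd $N$ and for spin greater than $1/2$, the ground state has complex Bethe
roots, and its description relies on the string hypothesis. The multiple integrals found by
Kitanine \cite{Kit} for higher spin depend on this hypothesis.

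There is a second approach, which works directly in infinite volume. It originates in Baxter's
corner transfer matrix \cite{Bax} and expresses correlation functions as traces of vertex
operators \cite{IIJMNT,JM}. These traces satisfy the quantum Knizhnik--Zamolodchikov (qKZ)
equations. Jimbo and Miwa \cite{JM96} proposed to use the same equations for gapless chains.
For spin $1/2$ they were solved by a recurrence relation in \cite{BJMST}. Their reduced form was
studied for higher spin in \cite{KNS,RK} and for general Lie algebras in \cite{KNR,Raz}. For
$\fo_N$ it was solved on two sites by Ribeiro \cite{Rib}. For the chains considered here, these
works assume that the thermodynamic limit exists, that it has suitable analytic properties, and
that these properties select one solution.

Behind these assumptions stands the question of uniqueness of the infinite-volume ground state.
It was settled for the XY chain by Araki and Matsui \cite{AM}. Recent results on the XXZ chain and
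on the spin-one Heisenberg chain can be found in \cite{Ryan,Tas26}. For half-integer spin,
Affleck and Lieb \cite{AL} showed that a unique ground state must be gapless, but their argument
does not apply to integer spin or to odd $N$. For spin $s\geq1$, and for $N\neq4$, we are not aware
of a proof even of the existence of the thermodynamic limit. Uniqueness is not a formal
consequence of integrability: the massive deformation of the spin $s$ chain has $2s+1$ vacua in
the description of \cite{IIJMNT}.

In the present paper we answer these questions for both families. The main results are the
following.
\begin{itemize}\itemsep=0pt
\item The infinite chain has exactly one ground state, and this state is gapless
(Theorem~\ref{th:main}). No translation invariance or symmetry of a competing state is assumed.
Hence the zero-temperature correlation functions converge for all boundary conditions.
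\item For every spin, the density matrices of this state satisfy the qKZ equations and are
determined by them (Theorems~\ref{th:limit} and~\ref{th:spin}).
\item For $\fo_N$, all density matrices are given by an explicit recurrence relation
(Theorem~\ref{th:oN}).
\end{itemize}

Our method is to attach vertex operators to an arbitrary density matrix of a finite chain. They
satisfy all the usual axioms except the exchange relation. We show that the error in this relation
is bounded by the energy of one bond, corrected by entropies. The qKZ equations then follow from
minimality of the energy. For $\fo_N$ they can be solved by Liouville's theorem. For higher spin
this argument fails, because the equations have poles with unknown residues. We overcome this by
a descent in which each step creates a zero needed at the later steps.

The paper is organized as follows. Section~\ref{s:prelim} introduces the models and the qKZ
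equations. In Section~\ref{s:vertex} we derive these equations from the energy--entropy inequality.
They are analyzed for $\fo_N$ in Section~\ref{s:oN} and for higher spin in Section~\ref{s:spin}.
Uniqueness and absence of a gap are proved in Section~\ref{s:unique}. Section~\ref{s:concl} lists
open questions, and two proofs are placed in the appendices.

\section{Preliminaries}\label{s:prelim}

\subsection{Algebraic context}

The space at each site is a $\fg$-module $V=\CC^N$ with an orthonormal basis $e_a$. It has an
invariant vector $\iota=\sum C_{ab}\,e_a\ot e_b$ in its tensor square, where $C$ is a real orthogonal
matrix with $C^{\rm t}=\epsilon C$, $\epsilon=\pm1$. We denote by $P$ the permutation of $V\ot V$ and set
$Q=\iota\iota^*$ and $\Rc=PR$. Each model has a crossing parameter $\kappa$, and we write
\[
\eta=\frac1{2\kappa},\qquad \gamma_a(x)=\frac{\Gamma(a+\eta x)}{\Gamma(a-\eta x)} .
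\]

{\bf The $\fo_N$ chain.} Here $\fg=\fo_N$, $N\geq3$, $C=1$ and $\kappa=N/2-1$. The $R$-matrix is \cite{ZZ}
\begin{equation}\label{RoN}
R(x)=-\fs(x)\,r(x),\qquad r(x)=\frac1{x+1}\Bigl(x-P+\frac{xQ}{x-\kappa}\Bigr),\qquad
\fs=\frac{\gamma_{1+\eta}\,\gamma_{1/2}}{\gamma_1\,\gamma_{1/2+\eta}} .
\end{equation}

{\bf The chain of spin $\ell/2$.} Here $\fg=\fo_3$, $\ell\geq1$, $N=\ell+1$ and $\kappa=1$. We take
$C_{ab}=(-1)^a\delta_{a+b,\ell}$ with $0\leq a,b\leq\ell$, so that $\epsilon=(-1)^\ell$. If $\Pi_J$ is the
projector onto spin $J$, then \cite{KRS}
\begin{equation}\label{Rspin}
\Rc(x)=\frac{\gamma_{1+\ell/2}(x)}{\gamma_1(x)}\sum_{J=0}^\ell\ \prod_{i=1}^J\frac{i-x}{i+x}\ \Pi_J .
\end{equation}

{\bf Properties of the $R$-matrices.} The following statements are standard up to scalar factors.
The scalar factors are checked by the functional equations of $\Gamma$ and Stirling's formula.
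\begin{itemize}\itemsep=0pt
\item[(R1)] $R$ satisfies the Yang--Baxter equation, $R(0)=P$ and $R(x)R(-x)=1$. It is a symmetric
matrix, commutes with $P$, and is unitary for $x\in\ii\RR$.
\item[(R2)] $R(\kappa-x)=\epsilon\,C_1R(x)^{{\rm t}_1}C_1^{-1}$.
\item[(R3)] $R$ is holomorphic and bounded for $0\leq\re x\leq\kappa$, and all its poles are real.
\item[(R4)] $R(x)=\theta^{\pm1}\bigl(1-\Omega/x+O(x^{-2})\bigr)$ as $\im x\to\pm\infty$ in any vertical strip.
Here $\theta^2=\epsilon$, and $\Omega$ is the split Casimir operator, equal to $P-Q$ for \eqref{RoN} and to
$2\,\mathbf S_1\cdot\mathbf S_2$ for \eqref{Rspin}.
\item[(R5)] Let $r_0(x)$ be the eigenvalue of $R(x)$ on the highest component of $V\ot V$. The total
change of $\arg r_0(\ii t)$ along $\RR$ is $-2\pi w$, where $w=1$ for \eqref{RoN} and $w=\ell/2$ for \eqref{Rspin}.
\end{itemize}

{\bf Hamiltonians.} The interaction is $h=-\Rc'(0)$. In terms of $\psi=\Gamma'/\Gamma$, it reads in the two cases
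\begin{align*}
h&=P-\frac Q\kappa-e_0,&
e_0&=\frac1\kappa\Bigl(\psi(1+\eta)-\psi(1)+\psi(\tfrac12)-\psi(\tfrac12+\eta)\Bigr)-1,\\
h&=\sum_{J=1}^\ell\sum_{i=1}^J\frac2i\,\Pi_J-e_0,& e_0&=\psi(1+\ell/2)-\psi(1).
\end{align*}
We write $h_j$ for $h$ acting on the sites $j$, $j+1$, and $H_{[a,b]}=\sum_{j=a}^{b-1}h_j$.
The constants $e_0$ are the energies per site predicted by the Bethe ansatz. The next proposition,
proved in Appendix~\ref{ApA}, confirms this prediction.

\begin{prop}\label{pr:energy}
For every $L$, the lowest eigenvalue of $H_{[1,L]}$ lies in $[-c_0,0]$, where $c_0=\kappa^{-1}\log N$.
\end{prop}

\subsection{Ground states}

Let $H=\sum_{j\in\ZZ}h_j$. A state $\varphi$ on the algebra of local operators is a {\it ground state} if
$\varphi(A^*[H,A])\geq0$ for all local $A$. It is {\it gapped} if there is $\Delta>0$ such that
$\varphi(A^*[H,A])\geq\Delta\,\varphi(A^*A)$ whenever $\varphi(A)=0$, and {\it gapless} otherwise
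\cite{BR,Tas22}. Every limit point of ground states of growing finite chains is a ground state.

We denote by $\varphi_B$ the density matrix of $\varphi$ on a finite set $B$, and by $S$ the von Neumann
entropy. A {\it channel} is a completely positive trace preserving map. Suppose that $\varphi'$ is obtained
from $\varphi$ by a channel with Kraus operators $K_i$ acting on the sites $a+1,\dots,b-1$. Then
\begin{equation}\label{kraus}
\varphi'(H_{[a,b]})-\varphi(H_{[a,b]})=\sum_i\varphi\bigl(K_i^*[H,K_i]\bigr),
\end{equation}
and this is non-negative if $\varphi$ is a ground state.

\subsection{The qKZ equations}

Let $\cD_k\subset\CC^k$ be the set of points with coordinates $x_i=a_i+y_i$, where the $a_i$ are real and
\begin{equation}\label{domain}
a_1\geq a_2\geq\dots\geq a_k\geq a_1-2\kappa,\qquad 0<\re y_i<\kappa .
\end{equation}
This set is open and convex. It is invariant under a common shift of all variables and under
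$(x_1,\dots,x_k)\mapsto(x_2,\dots,x_k,x_1-2\kappa)$.

\begin{defi}
An {\it admissible family} consists of functions $G^{(j)}_k\colon\cD_k\to V^{\ot k}$, where $k$ is even,
$j\in\ZZ/2\ZZ$ and $G^{(j)}_0=1$, with the following properties.
\begin{itemize}\itemsep=0pt
\item[(G1)] $G_k^{(j)}$ is holomorphic and bounded, and its values are $\fg$-invariant.
\item[(G2)] $G_k^{(j)}(\dots,x_{i+1},x_i,\dots)=\Rc_{i,i+1}(x_i-x_{i+1})\,G_k^{(j)}(\dots,x_i,x_{i+1},\dots)$.
\item[(G3)] $G_k^{(j)}(x_1+2\kappa,x_2,\dots,x_k)_{b_1b_2\dots b_k}=G_k^{(j+1)}(x_2,\dots,x_k,x_1)_{b_2\dots b_kb_1}$.
\item[(G4)] If $x_i=x_{i+1}+\kappa$, then
$\iota^*_{i,i+1}G_k^{(j)}(x_1,\dots,x_k)=\epsilon^j\,G^{(j)}_{k-2}(\dots,x_{i-1},x_{i+2},\dots)$.
\end{itemize}
Each identity is required wherever both sides are defined.
\end{defi}

The index $j$ will be the parity of a lattice site. It allows for a possible dimerization, which we
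have to exclude.

\section{From density matrices to the qKZ equations}\label{s:vertex}

\subsection{Vertex operators}

Let $\rho$ be a positive definite density matrix on a finite interval with right end $L$. Let $\cH_j$ be
the space of the sites $j,\dots,L$, and let $\rho_j$ be the reduction of $\rho$ to $\cH_j$. Define
$W_a\colon\cH_{j+1}\to\cH_j$ by $W_av=e_a\ot v$. Throughout this section $z=\eta x$. The {\it vertex operators} are
\[
\Phi^+_a(x)=\rho_{j+1}^{-z}\,W_a^*\,\rho_j^{z},\qquad
\Phi^-_a(x)=\epsilon^j\sum_bC_{ab}\,\rho_j^{1/2-z}\,W_b\,\rho_{j+1}^{z-1/2}.
\]
They map $\cH_j\to\cH_{j+1}$ and $\cH_{j+1}\to\cH_j$, and they are entire in $x$. We drop the site index when it
is fixed by the space on which an operator acts. Modular conjugates of the operators $W_a$ appear in
the theory of Cuntz algebras \cite{BJKW}.

From the definition and from $\sum W_aW_a^*=1$, $\sum W_a^*\rho_jW_a=\rho_{j+1}$ we get
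\begin{gather}
\Phi^\pm_a(x)\,\rho^{t}=\rho^{t}\,\Phi^\pm_a(x+2\kappa t),\qquad
\Phi^-_a(x)=\epsilon^j\sum_bC_{ab}\,\Phi^+_b(\kappa-\bar x)^*,\label{V1}\\
\sum_{a,b}C_{ab}\,\Phi^\mp_a(x+\kappa)\,\Phi^\pm_b(x)=\epsilon^j\quad\text{on }\cH_j,\qquad
\sum_a\Phi^\pm_a(x)^*\,\Phi^\pm_a(x)=1\quad\text{for }x\in\ii\RR .\label{V2}
\end{gather}
So $\Phi_a^\pm(x)$ is a contraction on the lines $\re x=0$ and $\re x=\kappa$. The three lines theorem gives
\begin{equation}\label{V3}
\|\Phi^\pm_a(x)\|\leq1,\qquad 0\leq\re x\leq\kappa .
\end{equation}

We write $\Phi(x)\Phi(y)$ for the family $\Phi_a(x)\Phi_b(y)$, viewed as a vector of $V\ot V$ with operator
entries. For two such families acting on $\cH_{j+1}$ we set
$\langle X,Y\rangle_\rho=\sum_{a,b}\tr(\rho_{j+1}X_{ab}^*Y_{ab})$. By \eqref{V2}, $\Phi^\pm(x)\Phi^\mp(y)$ is a
unit vector when $x$ and $y$ are imaginary.

\subsection{The energy--entropy inequality}

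Define the conditional entropies $s_j$ and the {\it defects} $d_j$ by
\begin{equation}\label{defect}
s_j=S(\rho_j)-S(\rho_{j+1}),\qquad d_j=2\kappa\tr(\rho h_j)-s_j+s_{j+1}.
\end{equation}

\begin{thm}\label{th:ineq}
For every $\rho$,
\[
d_j\ \geq\ \frac\pi{2\kappa}\int_\RR
\frac{\bigl\|\Phi^+(0)\Phi^-(\ii t)-\Rc(\ii t)\,\Phi^-(\ii t)\Phi^+(0)\bigr\|_\rho^2}{1+\cosh(\pi t/\kappa)}\,dt ,
\]
where the products act on $\cH_{j+1}$. In particular, $d_j\geq0$.
\end{thm}

\begin{proof}
We use complex interpolation, as in the refinements of strong subadditivity \cite{JRSWW}.
Take $j=1$, extend $\rho_2$ and $\rho_3$ to $\cH_1$ by the identity, and put
\[
Z(x)=\tr\bigl(\rho_1^{1-z}\,\rho_2^{z}\,\Rc_{12}(x)\,\rho_3^{-z}\,\rho_2^{z}\bigr).
\]
By (R3), $Z$ is holomorphic and bounded for $0\leq\re x\leq\kappa$. We have $Z(0)=1$ and $Z'(0)=-\eta d_1$.
Let $x$ be imaginary. Then $Z(x)$ is the expectation of a unitary operator, so $|Z(x)|\leq1$. On the other
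edge of the strip we take the trace over the first site and find
\[
Z(\kappa-x)=\sum_{a,b,c,d}\Rc(\kappa-x)_{ac,bd}\,
\tr\Bigl[\bigl(\rho_2^{-z}W_b^*\rho_1^{1/2+z}W_a\bigr)
\bigl(\rho_2^{1/2-z}W_c\,\rho_3^{z-1/2}W_d^*\rho_2^{1/2}\bigr)\Bigr].
\]
In components, (R2) reads $\sum_{b,c}C_{b'b}C_{c'c}\Rc(\kappa-x)_{ac,bd}=\epsilon\Rc(x)_{ab',c'd}$. Hence
\begin{equation}\label{edge}
Z(\kappa-x)=\bigl\langle\Phi^+(0)\Phi^-(x),\ \Rc(x)\,\Phi^-(x)\Phi^+(0)\bigr\rangle_\rho ,
\end{equation}
a scalar product of two unit vectors. Thus $|Z|\leq1$ in the whole strip. The harmonic function
$u=1-\re Z$ is bounded and non-negative, and the Poisson formula gives, for $0<\xi<\kappa$,
\[
u(\xi)\geq\frac1{2\kappa}\int_\RR\frac{\sin(\pi\xi/\kappa)\ u(\kappa-\ii t)}{\cosh(\pi t/\kappa)+\cos(\pi\xi/\kappa)}\,dt .
\]
By \eqref{edge}, $2u(\kappa-\ii t)$ is the squared norm in the statement. Divide by $\xi$ and let $\xi\to0$.
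\end{proof}

We call a sequence of positive definite density matrices {\it minimizing} if their intervals exhaust $\ZZ$
and $d_j\to0$ for every fixed $j$.

\begin{lem}\label{l:exch}
Along a minimizing sequence, for all imaginary $x$, $y$ and at every site,
\[
\bigl\|\Phi^+(y)\Phi^-(x)-\Rc(x-y)\Phi^-(x)\Phi^+(y)\bigr\|_\rho\to0,\qquad
\bigl\|\Phi^+(x)\Phi^-(y)-\Phi^-(x)\Phi^+(y)\bigr\|_\rho\to0 .
\]
\end{lem}

\begin{proof}
By \eqref{V1} we may take $y=0$. By \eqref{V1} and \eqref{V3}, the Hilbert--Schmidt norm of
$\Phi^\pm_a(x)\rho^{1/2}$ is at most $1$ for $|\re x|\leq\kappa$. So this function is uniformly Lipschitz on the
imaginary axis. The same holds for $\Phi_a(0)\Phi_b(x)\rho^{1/2}$ and for
$\Phi_a(x)\Phi_b(0)\rho^{1/2}=\Phi_a(x)\rho^{1/2}\Phi_b(\kappa)$. The first claim now follows from Theorem~\ref{th:ineq}.

For the second claim, let the products act on $\cH_2$ and put $K=\sum C_{ab}W_b^*\rho_2^{1/2}W_a^*$. Then
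$KK^*=\rho_3$, and by cyclicity of the trace
\[
\bigl\langle\Phi^-(x)\Phi^+(0),\Phi^+(x)\Phi^-(0)\bigr\rangle_\rho
=\tr\bigl(K^*\rho_3^{-z-1/2}K\rho_1^{z+1/2}\bigr)=\int\lambda^{z+1/2}\,dm(\lambda).
\]
Here $m$ is the spectral measure of the positive operator $X\mapsto\rho_3^{-1}X\rho_1$ in the unit vector $K$.
Since $\rho_3^{-1/2}K$ is a contraction, $\int\lambda\,dm\leq1$. The first claim at $x=0$ gives
$\int\lambda^{1/2}dm\to1$. Hence $\int(\lambda^{1/2}-1)^2dm\to0$, and the scalar product tends to $1$ for every
imaginary $x$.
\end{proof}

\subsection{Limits of the traces}

We need an elementary fact on difference equations.

\begin{lem}\label{l:atoms}
Let $c(x)$ be bounded and holomorphic in a vertical strip of width greater than $2\kappa$ containing $\ii\RR$.
Suppose that $c(\ii t)=\int e^{\ii t\xi}d\mu(\xi)$ for a finite measure $\mu$, and that
\[
c(x+2\kappa)=\vartheta\,(1+\beta/x)\,c(x)+O(x^{-2}),\qquad\im x\to+\infty,
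\]
with $|\vartheta|=1$ and $\beta\neq0$. Then $\mu$ has no atoms.
\end{lem}

\begin{proof}
By Cauchy's theorem, the mean value of $c(x)e^{-\xi x}$ is $\mu(\{\xi\})$ on the upper half of every vertical line.
So $(e^{2\kappa\xi}-\vartheta)\mu(\{\xi\})=0$, and an atom requires $\xi=0$ and $\vartheta=1$. In that case we
integrate $c$ around a rectangle with sides on $\re x=a$ and $\re x=a+2\kappa$. This shows that
$\int_1^Tc(a+\ii t)\,dt/t$ is bounded in $T$. But this integral is $\mu(\{0\})\log T+o(\log T)$.
\end{proof}

Let $\alpha_1,\dots,\alpha_k$ be signs with zero sum. We consider the traces
\begin{equation}\label{traces}
\sum_{b_1,\dots,b_k}\tr\bigl(\rho_j\,\Phi^{\alpha_1}_{b_1}(x_1)\cdots\Phi^{\alpha_k}_{b_k}(x_k)\bigr)\,
e_{b_1}\ot\dots\ot e_{b_k}.
\end{equation}
We also use the function $Y_j(x)=\tr(\rho_j^{1-z}\rho_{j+1}^z)$. If $\rho_j$ and $\rho_{j+1}$ have eigenvalues
$\lambda_m$, $\lambda'_n$ and rank one eigenprojectors $\pi_m$, $\pi'_n$, then $Y_j(x)=\int e^{x\xi}d\mu_j(\xi)$ with
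\begin{equation}\label{mu}
\mu_j=\sum_{m,n}\lambda_m\tr\bigl(\pi_m(1\ot\pi'_n)\bigr)\,\delta_{\eta\log(\lambda'_n/\lambda_m)} .
\end{equation}

\begin{thm}\label{th:limit}
Every minimizing sequence has a subsequence along which the following holds for all $j$.
\begin{itemize}\itemsep=0pt
\item[{\rm(i)}] The traces \eqref{traces} converge to functions $G^{(j)}_k$ which do not depend on the signs and
form an admissible family.
\item[{\rm(ii)}] The density matrix of the sites $j,\dots,j+n-1$ converges to the matrix with entries
\begin{equation}\label{density}
\langle b_1\dots b_n|D_n|a_1\dots a_n\rangle=\epsilon^{nj+\binom n2}\sum_{c_1,\dots,c_n}
C_{c_1a_1}\cdots C_{c_na_n}\,G^{(j)}_{2n}(\underbrace{\kappa,\dots,\kappa}_n,\underbrace{0,\dots,0}_n)_{c_1\dots c_nb_n\dots b_1}.
\end{equation}
\item[{\rm(iii)}] $s_j+s_{j+1}\to0$, and $\mu_j$ converges weakly to a probability measure without atoms.
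\end{itemize}
\end{thm}

\begin{proof}
At a point \eqref{domain}, a component of \eqref{traces} equals
\[
\tr\bigl(\rho^{1-\eta(a_1-a_k)}\,\Phi(y_1)\,\rho^{\eta(a_1-a_2)}\,\Phi(y_2)\cdots\rho^{\eta(a_{k-1}-a_k)}\,\Phi(y_k)\bigr).
\]
The exponents are non-negative and add up to $1$. By H\"older's inequality and \eqref{V3}, the component is
bounded by $1$. Montel's theorem gives a subsequence along which all traces converge locally uniformly
on $\cD_k$. The limits are invariant under a common shift of the variables.

{\it Relations {\rm(G2)--(G4)}.} Let $E$ be one of the two differences in Lemma~\ref{l:exch}, and let $X$, $X'$
be products of vertex operators with imaginary arguments. By \eqref{V1} and \eqref{V3},
$X'\rho^{1/2}=\rho^{1/2}X''$ with $\|X''\|\leq1$. Therefore $|\tr(\rho XE_{ab}X')|\leq\|E\|_\rho\to0$.
As functions of all the variables, these traces are uniformly bounded on $0\leq\re x_i\leq1/4$. The logarithm
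of their modulus is majorized by its iterated Poisson integral, so they tend to zero inside this region too.
The resulting identities extend by analyticity. The second difference shows that the limit does not depend on
the signs, and then the first one gives (G2).

By \eqref{V1} and cyclicity of the trace, (G3) holds with the index $j-\alpha_1$ on the right. Both values of
$\alpha_1$ are allowed, so $G_k^{(j)}$ depends only on the parity of $j$. Relation (G4) follows from \eqref{V2}.

{\it Invariance.} Fix imaginary $x_1,\dots,x_k$. Let $v_1,v_2,\dots$ be an orthonormal basis of a non-trivial
irreducible submodule of $(V^{\ot k})^*$, and put $A_m=v_m\bigl(\Phi^{\alpha_1}(x_1)\cdots\Phi^{\alpha_k}(x_k)\bigr)$.
By \eqref{V1}, for $|\re x|<2\kappa$,
\[
c(x):=\lim\sum_m\tr\bigl(\rho_j^{1-z}A_m^*\rho_j^zA_m\bigr)
=\pi\,G^{(j)}_{2k}(x+\kappa+x_k,\dots,x+\kappa+x_1,x_1,\dots,x_k).
\]
Here $\pi$ is, up to sign, the invariant functional which pairs this submodule with its dual. We move the
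first $k$ variables once around by (G3) and (G2). This produces $k^2$ $R$-matrices, and $\theta^{k^2}=1$.
The sum of their operators $\Omega$ acts on $\pi$ as minus the Casimir eigenvalue of the submodule, which is
non-zero. So $c$ satisfies the difference equation of Lemma~\ref{l:atoms}. On the other hand, the continuous
function $c(\ii t)-\sum_m|v_m(G^{(j)}_k)|^2$ is positive definite, being a limit of such functions. By Bochner's
theorem and Lemma~\ref{l:atoms}, $v_m(G^{(j)}_k)=0$. This completes the proof of (i).

{\it Statements {\rm(ii)} and {\rm(iii)}.} The entries of the density matrix are
$\tr(\rho_jW_{a_1}\cdots W_{a_n}W_{b_n}^*\cdots W_{b_1}^*)$. The point $(\kappa,\dots,\kappa,0,\dots,0)$ lies in
$\cD_{2n}$, and (ii) follows.

The function $Y_j(x)$ converges to $\epsilon^j\iota^*G_2^{(j)}(\kappa+x,0)$ for $|\re x|<2\kappa$. By (G3) the
limits satisfy $Y_j(x)=Y_{j+1}(-x)$. Since $Y_j'(0)=\eta s_j$, we get $s_j+s_{j+1}\to0$. The measures $\mu_j$
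converge by L\'evy's continuity theorem. Finally, $G_2^{(j)}(x+2\kappa,0)=R(x)G_2^{(j+1)}(x,0)$. So by (R4),
Lemma~\ref{l:atoms} applies to the limit of $Y_j+Y_{j+1}$.
\end{proof}

\section{Correlation functions in $\fo_N$-invariant chains}\label{s:oN}

Let $\mathsf G$ be the Barnes function, $\mathsf G(z+1)=\Gamma(z)\mathsf G(z)$, and set
\[
g(x)=b(\eta x)\,b(1-\eta x),\qquad
b(z)=\frac{\mathsf G(1+\eta+z)\,\mathsf G(\frac12+z)}{\mathsf G(1+z)\,\mathsf G(\frac12+\eta+z)} .
\]
Then $g(x+2\kappa)=\fs(x)g(x)$, and $g$ is holomorphic without zeros for $-\kappa<\re x<3\kappa$. The
asymptotic expansion of $\mathsf G$ gives $|g(x)|\asymp|\im x|^\eta$ at infinity in vertical strips.

Fix $x_2,\dots,x_k$ with $0<\re x_i<\kappa$ and with distinct imaginary parts, and write $x_{il}=x_i-x_l$.
The recurrence relation involves the following objects:
\begin{itemize}\itemsep=0pt
\item the rational matrix $A(x)=r_{1k}(x-x_k)\cdots r_{12}(x-x_2)$;
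\item the vector $G^{[i]}\in V^{\ot k}$ which has $\iota$ in the factors $1$, $i$ and
$G_{k-2}(x_2,\dots,x_{i-1},x_{i+1},\dots,x_k)$ in the other factors;
\item the vectors
\begin{align*}
v_i^+&=(-1)^{i+1}\,\frac{2\kappa}{Ng(\kappa)}\
\frac{r_{1k}(\kappa+x_{ik})\cdots r_{1,i+1}(\kappa+x_{i,i+1})\,G^{[i]}}
{\prod_{1<l<i}g(x_{il}+3\kappa)\,\prod_{l>i}g(x_{il}+\kappa)},\\
v_i^-&=(-1)^{i}\,\frac{2\kappa}{Ng(\kappa)}\
\frac{r_{12}(\kappa-x_{i2})\cdots r_{1,i-1}(\kappa-x_{i,i-1})\,G^{[i]}}
{\prod_{1<l<i}g(x_{il}+\kappa)\,\prod_{l>i}g(x_{il}-\kappa)};
\end{align*}
\item the products of $p$ factors, equal to $1$ for $p=0$,
\[
A^\pm_{i,p}=A\bigl(x_i\pm(2p+1)\kappa\bigr)^{\pm1}\cdots A(x_i\pm5\kappa)^{\pm1}A(x_i\pm3\kappa)^{\pm1}.
\]
\end{itemize}

\begin{thm}\label{th:oN}
For the $\fo_N$ chain there is at most one admissible family, and it does not depend on $j$. It is given by
\begin{equation}\label{G2}
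G_2(x_1,x_2)=\frac{g(x_1-x_2)}{Ng(\kappa)}\,\frac{\pi\zeta}{\sin\pi\zeta}\ \iota,\qquad\zeta=\eta(x_1-x_2-\kappa),
\end{equation}
and, for $k\geq4$ and $0<\re x<3\kappa$, by the convergent series
\begin{equation}\label{rec}
G_k(x,x_2,\dots,x_k)=\prod_{l=2}^kg(x-x_l)\sum_{p=0}^\infty(-1)^p\sum_{i=2}^k
\left(\frac{A^+_{i,p}\,v_i^+}{x-x_i-(2p+3)\kappa}+\frac{A^-_{i,p}\,v_i^-}{x-x_i+(2p+1)\kappa}\right).
\end{equation}
\end{thm}

The proof is given in Appendix~\ref{ApB}. The existence of an admissible family will follow from
Section~\ref{s:unique}. By iteration, $G_{2n}$ is an $(n-1)$-fold series of products of rational $R$-matrices.
Its analytic continuation to the point $(\kappa,\dots,\kappa,0,\dots,0)$ gives the density matrix
\eqref{density} of $n$ sites.

\section{Correlation functions in higher spin chains}\label{s:spin}

In this section $V$ has spin $\ell/2$ and $\kappa=1$. The $R$-matrix \eqref{Rspin} degenerates at
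$x=\pm1,\dots,\pm\ell$, while (G4) gives information only at the first of these points. So the argument used
for $\fo_N$ does not extend. We work instead with the reduced equations, in which the variables move in pairs.

\begin{thm}\label{th:spin}
For the chain of spin $\ell/2$, the functions
\[
G^{(j)}_{2n}(y_1+1,\dots,y_n+1,y_n,\dots,y_1),\qquad y_i\in\ii\RR,
\]
are the same for all admissible families.
\end{thm}

\subsection{Strings}

We recall some facts on the Yangian of $\fo_3$ \cite{CP,KRS}. A {\it string} is a set
$[a,b]=\{a,a+1,\dots,b\}\subset\CC$, possibly empty. A string $\sigma$ defines an evaluation module $U_\sigma$ of
spin $|\sigma|/2$. Two strings are in {\it special position} if their union is a string which contains both of
them properly.

Let $x$ be the centre of $\sigma$ minus the centre of $\tau$, and let $J_0$ be the lowest spin in $U_\sigma\ot U_\tau$.
Up to a scalar factor, the $R$-matrix $R_{\sigma\tau}$ acts on the component of spin $J$ as
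\begin{equation}\label{Rstring}
\prod_{i=J_0+1}^{J}\frac{x-i}{x+i}.
\end{equation}
One of these factors has a zero or a pole exactly when the strings are in special position.

We need one case of the fusion rule. Let $\sigma=[a,b+1]$ and $\sigma'=[a',b]$ with $a'<a\leq b+1$. Then there
is an exact sequence of Yangian modules
\begin{equation}\label{exact}
0\to U_{\sigma\cup\sigma'}\ot U_{\sigma\cap\sigma'}\to U_\sigma\ot U_{\sigma'}\to U_{[a',a-2]}\to0 ,
\end{equation}
in which the last map is the projection onto the lowest spin. The maps do not change under a common shift
of the strings. The operator $R_{\sigma\tau}R_{\sigma'\tau}$ induces the corresponding $R$-matrices on the submodule and
on the quotient, up to scalar factors.

Fix distinct $y_1,\dots,y_n\in\ii\RR$. Put $\tau_i=[y_i+1-\ell,y_i]$ and
$\cN=\bigotimes_i\bigl(U_{\tau_i}\ot U_{\tau_i-1}\bigr)$. Define an operator on $U_\sigma\ot\cN$ by
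\[
M_\sigma=M^{(n)}_\sigma\cdots M_\sigma^{(1)},\qquad M_\sigma^{(i)}=R_{\sigma,\tau_i-1}\,R_{\sigma\tau_i}.
\]
We normalize the two factors by the crossing relation
$R_{\sigma,\tau_i-1}=C\bigl(R_{\sigma\tau_i}^{-1}\bigr)^{\rm t}C^{-1}$, where $C$ and the transposition act in $V$.
All scalar factors then cancel, and $M_\sigma$ is rational in the position of $\sigma$. By the Yang--Baxter
equation, the $n$ pairs can be put in any order by a change of basis in $\cN$ which does not depend on $\sigma$.

\begin{lem}\label{l:M}
\begin{itemize}\itemsep=0pt
\item[{\rm(i)}] $M_\sigma$ has at most simple poles, and only where $\sigma$ is in special position with some
$\tau_i$. The same holds for $M_\sigma^{-1}$, with $\sigma+1$ in place of $\sigma$.
\item[{\rm(ii)}] If $\sigma=[y_1-\ell-p,y_1-1]$ with $p\geq0$, then $M_\sigma^{-1}$ is regular, and its image lies in the
subspace where $U_\sigma\ot U_{\tau_1}$ has spin $p/2$.
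\item[{\rm(iii)}] In the situation \eqref{exact}, $M_\sigma M_{\sigma'}$ induces $M_{\sigma\cup\sigma'}M_{\sigma\cap\sigma'}$ on the
submodule and $M_{[a',a-2]}$ on the quotient.
\item[{\rm(iv)}] $M_{\sigma+u}\to1$ as $u\to\infty$. If $|\sigma|=2p$, then $M_{\sigma+u}=1+2p(p+1)/u+O(u^{-2})$ on the
$\fg$-invariant vectors.
\end{itemize}
\end{lem}

\begin{proof}
By the crossing relation, $M^{(i)}_\sigma$ is bilinear in $R_{\sigma\tau_i}$ and its inverse. In the same way,
$(M^{(i)}_\sigma)^{-1}$ is bilinear in $R_{\sigma,\tau_i-1}=R_{\sigma+1,\tau_i}$ and its inverse. So (i) follows from \eqref{Rstring}.

In (ii), $\sigma+1$ contains $\tau_1$, so we can normalize $R_{\sigma,\tau_1-1}$ to be regular and invertible. Then the
leftmost factor $R_{\sigma\tau_1}^{-1}$ of $M_\sigma^{-1}$ is regular as well. It is evaluated at $x=-J_0-1$ with $J_0=p/2$.
By \eqref{Rstring}, it is a multiple of the projector onto spin $J_0$.

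Statement (iii) holds because $M_\sigma^{(i)}M^{(i)}_{\sigma'}$ is built from $R_{\sigma\tau_i}R_{\sigma'\tau_i}$ by the same bilinear
rule. For (iv), we have $M_{\sigma+u}=1-2\,\mathbf S_\sigma\cdot\mathbf S_\cN/u+O(u^{-2})$, and
$\mathbf S_\sigma\cdot\mathbf S_\cN=-p(p+1)$ on invariant vectors.
\end{proof}

\subsection{Proof of Theorem~\ref{th:spin}}

{\bf The reduced equation.} We use induction on $n$, the case $n=0$ being trivial. Let $\delta G$ be the difference
of two admissible families, and assume that the theorem holds for $n$ pairs. By continuity we may take the $y_i$
distinct. For either choice of the sign, put
\[
F(u)=\bigl(\delta G_{2n+2}^{(0)}\pm\delta G_{2n+2}^{(1)}\bigr)(u+2,u+1,y_1+1,\dots,y_n+1,y_n,\dots,y_1).
\]
By (G3), it is enough to prove that $F=0$. The function $F$ is holomorphic and bounded for $|\re u|<1$, and its
values are invariant. By (G4) and the induction hypothesis, $\iota_{12}^*F=0$.

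Let $-1<\re u<0$. We move the variable $u+1$ to the last place by (G2), and all intermediate points lie in
$\cD_{2n+2}$. Then we apply (G3). We also identify the last $2n$ tensor factors with $\cN$, by means of the
$R$-matrices which bring $y_i$ next to $y_i+1$. They are regular and invertible because $y_i-y_l\notin\RR$.
Using (R2), we obtain
\begin{equation}\label{rqKZ}
F(u+1)=\pm P_{12}\,M_{[u+1-\ell,u]}\,F(u)
\end{equation}
with a constant sign, where $M$ acts on the second factor and on $\cN$. Thus $F$ extends to a meromorphic function.

We call a meromorphic function {\it tame} if its values are invariant, its poles lie in $\bigcup_i(y_i+\ZZ)$, and
it is bounded as $|\im u|\to\infty$ in every vertical strip. The function $F$ is tame.

{\bf The descent.} For $0\leq p\leq\ell$ consider the strings
\[
O_p(u)=[u+2-\ell-p,\,u+1],\quad I_p(u)=[u+1-\ell+p,\,u],\quad K_p(u)=[u+2-\ell-p,\,u+1-\ell+p],
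\]
of lengths $\ell+p$, $\ell-p$ and $2p$. For $p<\ell$, the sequence \eqref{exact} becomes
\begin{equation}\label{exact2}
0\to U_{O_{p+1}(u+1)}\ot U_{I_{p+1}(u+1)}\to U_{I_p(u+2)}\ot U_{O_p(u)}\to U_{K_p(u)}\to0 .
\end{equation}
For $p=\ell$ the string $I_p$ is empty and $K_p=O_p$.

We construct tame functions $F_p(u)\in U_{O_p(u)}\ot U_{I_p(u)}\ot\cN$, such that $F_p=0$ implies $F=0$, and
\begin{equation}\label{step}
F_p(u+2)=M_{O_p(u)}\widetilde F_p(u),\qquad\text{where}\quad\widetilde F_p(u)=M_{I_p(u)}F_p(u).
\end{equation}
We also require, for all $i$, the following orders of vanishing:
\begin{equation}\label{orders}
\ord_{y_i}F_p\geq\lfloor p/2\rfloor,\qquad\ord_{y_i-1}\widetilde F_p\geq\lceil p/2\rceil .
\end{equation}
By \eqref{rqKZ}, the function $F_0=F$ has these properties.

Suppose that $F_p$ is constructed. We regard $\widetilde F_p(u)$ as a vector of $U_{I_p(u+2)}\ot U_{O_p(u)}\ot\cN$
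and denote by $\chi_p(u)$ its image in $U_{K_p(u)}\ot\cN$. Equation \eqref{step} and Lemma~\ref{l:M}(iii) give
\begin{equation}\label{step2}
\widetilde F_p(u+2)=M_{I_p(u+2)}M_{O_p(u)}\widetilde F_p(u),\qquad\chi_p(u+2)=M_{K_p(u)}\,\chi_p(u).
\end{equation}
Moreover, $\widetilde F_p(u-2)=M_{O_p(u-2)}^{-1}F_p(u)$, and at $u=y_i$ this matrix is the one of
Lemma~\ref{l:M}(ii). Hence
\begin{equation}\label{orders2}
\ord_{y_i-2}\widetilde F_p\geq\lfloor p/2\rfloor .
\end{equation}

{\bf Vanishing of $\chi_p$.} We have $\chi_0=0$ because $\iota_{12}^*F=0$. Let $p\geq1$. We continue $\chi_p$ to the
left by
\[
\chi_p(u-2)=M_{K_p(u-2)}^{-1}\,\chi_p(u).
\]
Take $u=y_i-m$ with $m\geq1$. The string $K_p(u-1)$ is in special position with $\tau_i$ only for $m\leq p$. So,
starting from $y_i-1$, we meet at most $\lceil p/2\rceil$ simple poles, and starting from $y_i-2$ at most
$\lfloor p/2\rfloor$. They are cancelled by the zeros in \eqref{orders} and \eqref{orders2}. Therefore $\chi_p$ is
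holomorphic for $\re u<0$.

Put $f(u)=(-u)^{-p(p+1)}\chi_p(u)$. Lemma~\ref{l:M}(iv) gives $f(u-2)=(1+O(u^{-2}))f(u)$. So the limit
$f_\infty(u)=\lim_{m\to\infty}f(u-2m)$ exists and is an entire $2$-periodic function. In the strip
$-3\leq\re u\leq-1$ we have $f_\infty(u)=(1+O(|\im u|^{-1}))f(u)$. This tends to zero as $|\im u|\to\infty$, since
$\chi_p$ is tame. Liouville's theorem gives $f_\infty=0$. Then $f$ vanishes for large $|\im u|$, and $\chi_p=0$.

If $p=\ell$, this means that $F_\ell=0$, and the proof is finished. Let now $p<\ell$.

{\bf An additional zero.} We claim that
\begin{equation}\label{gain}
\ord_{y_i-2}\widetilde F_p\geq\lfloor p/2\rfloor+1 .
\end{equation}
After reordering the pairs we may take $i=1$. Let $v$ be the Taylor coefficient of order $\lfloor p/2\rfloor$. By
Lemma~\ref{l:M}(ii), $v$ has spin $p/2$ in $U_{O_p}\ot U_{\tau_1}$. Since $\chi_p=0$, its projection onto spin $p$ in
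$U_{I_p}\ot U_{O_p}$ vanishes. Decompose $v$ according to the total spin $J$ of these three factors, so that
$|\ell/2-p|\leq J\leq\ell/2$. On each component the projection is a non-zero multiple of the $6j$-symbol
\[
\begin{Bmatrix}(\ell-p)/2&(\ell+p)/2&p\\ \ell/2&J&p/2\end{Bmatrix}.
\]
All four triangle conditions hold, and one triangle is degenerate: $(\ell+p)/2=\ell/2+p/2$. So Racah's sum for this
symbol consists of a single non-zero term. Hence $v=0$, which proves \eqref{gain}.

{\bf End of the induction step.} Since $\chi_p=0$, the function $\widetilde F_p$ takes values in the submodule of
\eqref{exact2}. Define $F_{p+1}(u+1)=\widetilde F_p(u)$. This function is tame, it vanishes only if $F_p$ does, and it
satisfies \eqref{step} by \eqref{step2} and Lemma~\ref{l:M}(iii). By \eqref{orders} and \eqref{gain},
\[
\ord_{y_i}F_{p+1}\geq\lfloor(p+1)/2\rfloor,\qquad\ord_{y_i-1}F_{p+1}\geq\lceil(p+1)/2\rceil .
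\]
The string $I_{p+1}(y_i-1)$ is contained in $\tau_i$, so $M_{I_{p+1}(u)}$ is regular at $y_i-1$. This gives
\eqref{orders} for $p+1$.\qed

\begin{rem}
The proof uses only the reduced equation \eqref{rqKZ}, the condition $\iota_{12}^*F=0$, invariance, and
boundedness in the strip. So these conditions suffice to identify the solution in the approach of \cite{KNS,RK},
for every spin and any number of sites.
\end{rem}

\section{Uniqueness of the ground state}\label{s:unique}

\begin{thm}\label{th:main}
The $\fo_N$ chain, for every $N\geq3$, and the chain of spin $\ell/2$, for every $\ell$, have exactly one ground
state $\omega$. It is translation invariant, $\fg$-invariant and gapless, and $\omega(h_j)=0$. Admissible families exist,
and any of them gives the density matrices of $\omega$ by \eqref{density}.
\end{thm}

\begin{proof}
{\it Step 1. States of finite energy.} For a state $\varphi$ of the infinite chain set
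\[
s_j(\varphi)=\lim_{L\to\infty}\bigl(S(\varphi_{[j,L]})-S(\varphi_{[j+1,L]})\bigr).
\]
The limit exists by strong subadditivity \cite{LR}, and $|s_j(\varphi)|\leq\log N$. Define $d_j(\varphi)$ as in
\eqref{defect}. Then $d_j(\varphi)\geq0$ by Theorem~\ref{th:ineq} and continuity, and
\begin{equation}\label{tele}
\sum_{j=a}^{b-1}d_j(\varphi)=2\kappa\,\varphi(H_{[a,b]})-s_a(\varphi)+s_b(\varphi).
\end{equation}
We say that $\varphi$ has {\it finite energy} if $\sup_{a,b}\varphi(H_{[a,b]})<\infty$. In this case $\sum_jd_j(\varphi)<\infty$.
Every ground state has finite energy. Indeed, apply \eqref{kraus} to the channel which prepares the lowest
eigenvector of $H_{[a+1,b-1]}$. Then Proposition~\ref{pr:energy} gives $\varphi(H_{[a,b]})\leq2\|h\|$.

{\it Step 2. The state $\omega$.} Suppose that $j_\nu$ is a sequence of sites such that $d_{j+j_\nu}(\varphi)\to0$ for all $j$.
Move $j_\nu$ to the origin, restrict $\varphi$ to a sufficiently long interval, and perturb the density matrix slightly
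to make it positive definite. This gives a minimizing sequence, with $s_0-s_{j_\nu}(\varphi)\to0$. In particular,
minimizing sequences and admissible families exist.

By Theorems~\ref{th:limit}, \ref{th:oN} and~\ref{th:spin}, all minimizing sequences converge to the same
$\fg$-invariant state $\omega$, given by \eqref{density}. It is translation invariant, because
$\epsilon^{k/2}G_k^{(j+1)}$ is admissible whenever $G_k^{(j)}$ is. Along any minimizing sequence,
$s_j+s_{j+1}\to0$ and $s_j-s_{j+1}\to2\kappa\,\omega(h_0)$ for all $j$. Hence $\omega(h_0)=0$ and $s_j\to0$.

Let $\varphi$ have finite energy. We conclude that its translates tend to $\omega$ in both directions, and that
$s_j(\varphi)\to0$ as $j\to\pm\infty$. If $A$ is local and the interval $I$ does not meet its support, then
$H_I+c_0\geq0$ implies
\[
\varphi\bigl(A^*(H_I+c_0)A\bigr)\leq\|A\|^2\,\varphi(H_I+c_0).
\]
So the normalized state $\varphi(A^*\cdot A)$ has finite energy too. By linearity, for local $A$, $B$ and the
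translates $B_j$ of $B$,
\begin{equation}\label{cluster}
\varphi(AB_j)\to\varphi(A)\,\omega(B),\qquad j\to\pm\infty .
\end{equation}

{\it Step 3. Recovery channels.} We use the following theorem \cite{JRSWW}. For a density matrix $\rho_{XBY}$
there is a channel $\mathcal R$ from $B$ to $BY$ such that $\mathcal R(\rho_B)=\rho_{BY}$ and
\[
-2\log\bigl\|\rho_{XBY}^{1/2}\,\mathcal R(\rho_{XB})^{1/2}\bigr\|_1\leq S(X|B)-S(X|BY).
\]
We apply it to $\omega$. Let $X=\{a,b\}$ and $\Lambda=[a+1,b-1]$ with $|\Lambda|>2m$. Let $B$ consist of the first $m$ and
the last $m$ sites of $\Lambda$, and let $Y=\Lambda\setminus B$. Write $S_n=S(\omega_{[1,n]})$. By strong subadditivity,
$S_{n+1}-S_n$ decreases to a limit $s$, and the right-hand side is at most $2(S_{m+1}-S_m-s)$. So for every
$\delta>0$ there is an $m$, independent of $a$ and $b$, such that
\begin{equation}\label{recover}
\mathcal R(\omega_B)=\omega_\Lambda,\qquad\bigl|\tr\bigl(\mathcal R(\omega_{XB})(h_a+h_{b-1})\bigr)\bigr|\leq\delta .
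\end{equation}

{\it Step 4. Uniqueness.} Let $\varphi$ be a ground state. Fix $\delta$ and the corresponding $m$. Let $\Pi$ be the
support projector of $\omega_{[1,m]}\ot\omega_{[1,m]}$ on $B$, and consider the channel
\[
\mathcal P(\varrho)=\Pi\varrho\,\Pi+\tr\bigl((1-\Pi)\varrho\bigr)\,\omega_B .
\]
It leaves $\omega_{XB}$ unchanged. Let $\varphi'$ be obtained from $\varphi$ by discarding $Y$ and applying $\mathcal R\mathcal P$ to $B$.

Take $-a$ large and then $b$ large. By \eqref{cluster}, both $\varphi_{XB}$ and $\omega_{XB}$ are as close as we wish to
$\omega_{[0,m]}\ot\omega_{[0,m]}$. Then $\varphi'(h_a+h_{b-1})\leq2\delta$ by \eqref{recover}. We also get
$\mathcal P(\varphi_B)\leq(1+\delta)\omega_B$, since both matrices are supported on the range of $\Pi$ and are close to a fixed
matrix which is positive definite there. Thus $\varphi'_\Lambda\leq(1+\delta)\omega_\Lambda$, and
\[
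\varphi'(H_\Lambda+c_0)\leq(1+\delta)\,\omega(H_\Lambda+c_0)=(1+\delta)c_0 .
\]
Now \eqref{kraus} gives $\varphi(H_{[a,b]})\leq(2+c_0)\delta$ for arbitrarily large $-a$ and $b$. By \eqref{tele} and Step~2,
all the defects $d_j(\varphi)$ vanish. Step~2 with $j_\nu=0$ then gives $\varphi=\omega$.

{\it Step 5. Absence of a gap.} Suppose that $\omega$ has a gap $\Delta$, and take $\delta=\Delta/5$. Let $K_i$ be Kraus
operators of the channel which discards $Y$ and applies $\mathcal R$. They can be chosen of rank at most $q=N^{2m}$.
We apply the gap inequality to $K_i-\omega(K_i)$ and use \eqref{kraus} and \eqref{recover}. This gives
$\sum_i|\omega(K_i)|^2\geq4/5$.

If $\Pi_i$ projects onto the range of $K_i$, then $|\omega(K_i)|^2\leq\omega(\Pi_i)\,\omega(K_i^*K_i)$. So the $q$ largest
eigenvalues of $\omega_\Lambda$ add up to at least $4/5$, for every long interval $\Lambda$. Consider the minimizing sequence
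obtained from $\omega$ in Step~2. The weights in \eqref{mu} form a probability distribution on pairs $(m,n)$ with
marginals $\lambda_m$ and $\lambda'_n$. Hence some $q^2$ pairs carry weight at least $1/2$, and $\mu_j$ has an atom of mass at
least $1/(2q^2)$ for all late terms of the sequence. This contradicts Theorem~\ref{th:limit}(iii).
\end{proof}

\begin{cor}
Consider the chain on $[-L,L']$ with periodic or open boundary conditions, or with any interaction added on the
end sites. As $L,L'\to\infty$, the expectation of a local operator $A$ in any ground state tends to $\omega(A)$. The same
holds for Gibbs states whose temperature tends to zero at any rate.
\end{cor}

\begin{proof}
Every limit point is a ground state. For Gibbs states this follows from the energy--entropy balance
inequality \cite[Theorem~5.3.15]{BR}.
\end{proof}

\section{Conclusion}\label{s:concl}

We have shown that the $\fo_N$-invariant chains and the integrable chains of arbitrary spin have a unique and
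gapless ground state, whose correlation functions are determined by the qKZ equations. For $\fo_N$ these
functions are given by the recurrence relation \eqref{rec}.

Several questions remain open. For higher spin we have characterized the density matrices, but we have not
written them explicitly. Theorem~\ref{th:spin} reduces the justification of the integrals of \cite{Kit} to a check
of functional equations and bounds. We have not studied the behaviour at large distances. Finally,
Section~\ref{s:vertex} uses only the general properties (R1)--(R4), whereas the descent of Section~\ref{s:spin} is
specific to rank one. A new argument is needed for higher representations of algebras of higher rank.

\appendix

\section{Proof of Proposition~\ref{pr:energy}}\label{ApA}

Let $U_L(x)=\Rc_{L-1,L}(x)\cdots\Rc_{12}(x)$. For real $t$ the operator
$H_L(t)=-U_L(\ii t)^{-1}U_L'(\ii t)$ is self-adjoint, and $H_L(0)=H_{[1,L]}$. Let $E_L(t)$ be its lowest eigenvalue.

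{\bf Lower bound.} Up to a permutation of the factors, $U_L=R_{1L}\cdots R_{12}$. For $\re x=\kappa$, the transpose
of this product in the factors $2,\dots,L$ is unitary by (R2). So its $N^2$ blocks with respect to the first factor
have norm at most $1$, and $\|U_L(x)\|\leq N$. The three lines theorem gives $\|U_L(x)\|\leq N^{\re x/\kappa}$.
Differentiating at $\re x=0$, we get $E_L(t)\geq-c_0$.

{\bf Rational solutions of the exchange relations.} Put $\Rc^0=\Rc/r_0$. Solutions of the following kind are known
from the study of loop and vertex models \cite{DZ,FZ}. We give a direct construction.

\begin{lem}\label{l:rat}
For $L=2m$ there is a non-zero rational function $\Psi(x_1,\dots,x_L)\in V^{\ot L}$ which satisfies {\rm(G2)} with $\Rc^0$
in place of $\Rc$. Its denominator is a product of factors $x_a-x_b+c$ with $a<b$ and $c>0$, and its degree in each
variable is at most $-wL$.
\end{lem}

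\begin{proof}
We first treat $\fo_N$ and spin $1/2$. In these two cases we put
\[
q(x)=(1+x)(\kappa+x),\quad T=1;\qquad\qquad q(x)=1+x,\quad T=\prod_{i=1}^m(x_{2i-1}x_{2i})^{i-1}.
\]
Then $q(-x)\Rc^0(x)$ is a polynomial, $\Rc^0(\infty)=P$, and $\Rc^0(x)\iota=\iota\,q(x)/q(-x)$. The operators
\[
\Psi\mapsto\Rc^0_{i,i+1}(x_{i+1}-x_i)\,\Psi(\dots,x_{i+1},x_i,\dots)
\]
define an action of the symmetric group, and we look for an invariant function. The function
\[
\Psi_0=T\ \prod_{i=1}^m\frac1{q(x_{2i-1}-x_{2i})}\
\prod_{\substack{a<b\\(a,b)\neq(2i-1,2i)}}\frac1{x_a-x_b}\ \ \iota^{\ot m}
\]
is fixed by the transpositions $(2i-1,2i)$. Let $\Psi$ be the sum of $\sigma\Psi_0$ over the permutations with
$\sigma(2i-1)<\sigma(2i)$ for all $i$. Then $\Psi$ is invariant.

A reduced word for $\sigma$ involves only matrices $\Rc^0(x_b-x_a)$ with $a<b$. So the denominators are of the required
form, apart from simple poles at $x_a=x_b$. For $b=a+1$, invariance and $\Rc^0(0)=1$ show that the residue equals its
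negative. The other cases reduce to this one by invariance. The degree in each variable is at most $-L$ for $\fo_N$,
and at most $-m$ for spin $1/2$.

It remains to see that $\Psi\neq0$. We rescale all variables to infinity and multiply the leading term by
$\prod_{a<b}(x_a-x_b)$. For $\fo_N$, its component along $e_1^{\ot L}$ is a non-zero multiple of
$\operatorname{Pf}\bigl(1/(x_a-x_b)\bigr)$. For spin $1/2$ we get a non-zero multiple of the exterior product of the $L$
independent vectors $e_ax^i$, $0\leq i<m$.

For spin $\ell/2$ we use fusion \cite{KRS}. Take the tensor product over $c=1,\dots,\ell$ of the spin $1/2$ solutions
$\Psi(x_1+c,\dots,x_L+c)$. Apply the matrices $\Rc^0$ of spin $1/2$ which bring the variables to the order
$x_1+1,\dots,x_1+\ell,x_2+1,\dots$. Then project each group of $\ell$ factors onto the symmetric power. By the
Yang--Baxter equation, the result satisfies the exchange relations of spin $\ell/2$. The new poles are at
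$x_a-x_b=c-c'-1$ with $a<b$ and $c<c'$, and the degree is at most $-\ell m$. The leading term at infinity is the
sitewise symmetric $\ell$-th power of the previous one, so it is non-zero.
\end{proof}

{\bf Upper bound.} For a generic $y\in\CC^{L-1}$, let $f(x)$ be the first non-zero Taylor coefficient of
$\Psi(x,\xi y)$ in $\xi$. The corresponding coefficient of $\Psi(\xi y,x)$ is $\hat f=r_0^{1-L}U_Lf$. Both functions have
degree at most $-wL$. The poles of $f$ are negative and those of $\hat f$ are positive.

Let $\partial$ denote the derivative in $\re x$ at $x=\ii t$. For a vector polynomial $p$ we have
\[
\int_\RR\bigl|\partial\log\|p\|\bigr|\,dt\leq\pi\deg p .
\]
Indeed, this is clear for scalar polynomials, and $\partial\log\|p\|$ is the average of $\partial\log|\langle v,p\rangle|$ over
unit vectors $v$. Each negative pole contributes $-\pi$ to $\int\partial\log\|f\|\,dt$, and each positive pole contributes
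$\pi$ to the same integral for $\hat f$. Therefore
\[
\int_\RR\partial\log\|f\|\,dt\leq-\pi wL,\qquad\int_\RR\partial\log\|\hat f\|\,dt\geq\pi wL .
\]
Since $U_L(\ii t)$ is unitary,
\[
\frac{\langle f,H_L(t)f\rangle}{\|f\|^2}=\partial\log\|f\|-\partial\log\|\hat f\|-(L-1)\frac d{dt}\arg r_0(\ii t).
\]
With (R5) we obtain $\int E_L(t)\,dt\leq-2\pi w<0$ for even $L$.

The factorization of $U_{L+L'-1}$ into two products gives $E_{L+L'-1}(t)\geq E_L(t)+E_{L'}(t)$. Hence
\[
e(t)=\lim_{L\to\infty}\frac{E_L(t)}{L-1}=\sup_L\frac{E_L(t)}{L-1}
\]
exists and is lower semicontinuous. It is non-negative by the lower bound. By (R4),
$|E_L(t)|/(L-1)\leq\|H_2(t)\|=O(t^{-2})$, so dominated convergence gives $\int e(t)\,dt\leq0$. Thus $e$ vanishes
identically, and $E_L(0)\leq0$.\qed

\section{Proof of Theorem~\ref{th:oN}}\label{ApB}

We recover a solution from its residues, as was done for spin $1/2$ in \cite{BJMST}. For an admissible family put
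\[
F^{(j)}(x)=\frac{G^{(j)}_k(x,x_2,\dots,x_k)}{\prod_{l=2}^kg(x-x_l)} .
\]
This function is holomorphic for $0<\re x<3\kappa$, and it is $O(|\im x|^{-(k-1)\eta})$ at infinity. Relations (G2) and (G3) give
\begin{equation}\label{Feq}
F^{(j)}(x+2\kappa)=-A(x)\,F^{(j+1)}(x).
\end{equation}
The matrix $r(x)=r(-x)^{-1}$ has poles only at $-1$ and $\kappa$, and its residue at $\kappa$ is $2\kappa Q/N$. So the only
poles of $A$ with $\re x\geq\kappa$ are $x_i+\kappa$, and the only poles of $A^{-1}$ with $\re x\leq0$ are $x_i-\kappa$. Hence
$F^{(j)}$ extends to a meromorphic function, with at most simple poles at $x_i+(2p+3)\kappa$ and $x_i-(2p+1)\kappa$, $p\geq0$.

{\bf Residues.} Let $v$ denote the vector $G_k^{(j+1)}(x_i+\kappa,x_2,\dots,x_k)$. By (R2),
$\iota^*_{1i}R_{1l}(\kappa-y)=\iota^*_{1i}R_{il}(y)$. Therefore
\begin{align*}
\iota^*_{1i}R_{1,i-1}(\kappa+x_{i,i-1})\cdots R_{12}(\kappa+x_{i2})\,v
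&=\iota^*_{1i}R_{2i}(x_{2i})\cdots R_{i-1,i}(x_{i-1,i})\,v=G^{(j+1)}_{k-2},\\
\iota^*_{1i}R_{1,i+1}(\kappa-x_{i,i+1})\cdots R_{1k}(\kappa-x_{ik})\,v
&=\iota^*_{1i}R_{ik}(x_{ik})\cdots R_{i,i+1}(x_{i,i+1})\,v=G^{(j)}_{k-2},
\end{align*}
where $G_{k-2}$ depends on the $x_l$ with $l\neq1,i$. In the first line the $R$-matrices move $x_i$ to the second place,
and we apply (G4). In the second line they move $x_i$ to the last place, and we apply (G3) and (G4).

Now we take the residues of \eqref{Feq} and of the inverse relation, and use $R=-\fs r$ and $\fs(x)=g(x+2\kappa)/g(x)$.
We find that the residues of $F^{(j)}$ at $x_i+3\kappa$ and $x_i-\kappa$ are $v_i^+$ and $v_i^-$, built from $G_{k-2}^{(j+1)}$ and
$G^{(j)}_{k-2}$ respectively. The remaining residues follow from \eqref{Feq}.

{\bf Uniqueness.} Suppose that two admissible families agree for $k-2$ variables. Then the differences of their
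functions $F^{(j)}$ are entire. Since $A^{\pm1}=1+O(1/x)$, equation \eqref{Feq} shows that they grow at most polynomially.
So they are polynomials. They tend to zero along a vertical line, hence they vanish. By induction and analyticity, the
admissible family is unique. The family $G^{(j+1)}_k$ is also admissible, so there is no dependence on $j$.

{\bf The case $k=2$.} By invariance $F=f\iota$ with a scalar function $f$, and $r(x)\iota=\iota\,(x+\kappa)/(x-\kappa)$. By \eqref{Feq},
the function $f\sin(\pi\zeta)/\zeta$ has period $1$ in $\zeta$. It is holomorphic in a strip of width $3/2$ and it is
$o(e^{\pi|\im\zeta|})$, so it is constant. The constant is fixed by (G4), and we get \eqref{G2}.

{\bf The case $k\geq4$.} The residues of $F$ at $x_i+(2p+3)\kappa$ and $x_i-(2p+1)\kappa$ are $(-1)^pA^\pm_{i,p}v_i^\pm$. On invariant
vectors $\sum_l(P-Q)_{1l}=1-N$. So on these vectors
\[
A(x)=1+\frac{2\kappa\beta}x+O(x^{-2}),\qquad\beta=1-(k-2)\eta<1 .
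\]
Choose $\xi\in(0,\kappa)$ such that the lines $\re y\in\xi+2\kappa\ZZ$ avoid the poles of $A^{\pm1}$. On these lines the norm of
$A(y)^{\pm1}$ on invariant vectors is at most $|1+2\kappa/y|^{\pm\beta}(1+c|y|^{-2})$. We iterate \eqref{Feq} from the line
$\re y=\xi$ and use $\beta+(k-1)\eta=1+\eta$. This gives
\[
\|F(y)\|\leq c'\,|y|^\beta\,(1+|\im y|)^{-1-\eta}.
\]
Apply Cauchy's theorem to $F(y)/(y-x)$ between the lines $\re y=\xi-2\kappa(m+1)$ and $\re y=\xi+2\kappa(m+2)$.
This strip contains exactly the poles with $p\leq m$, and $F$ tends to zero at infinity in it. The integrals over
the two lines are $O(m^{\beta-1})$. Letting $m\to\infty$, we obtain \eqref{rec}.\qed

\end{document}
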